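\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ba}{\boldsymbol{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\zzz}{\widehat{\mathbb{Z}}^d_{\geq 2}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\head}[1]{\medskip\begin{flushleft}\textbf{#1}\end{flushleft}}

\begin{document}
\title{THE FROBENIUS NUMBERS IN HIGH DIMENSION}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Marklof proved that the normalized Frobenius number $F(\ba)$ of a random vector with $d$ coprime entries has a limit distribution. We locate this distribution as $d\to\infty$: asymptotically almost all $\ba$ satisfy
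\[
\big(F(\ba)+a_1+\dots+a_d\big)^{d-1}=\big(d\log d+d\log\log d+d+o(d)\big)\,(d-1)!\,a_1\cdots a_d .
\]
Equivalently, the covering density of a random lattice in $\R^n$ with respect to a simplex is $n\log n+n\log\log n+n+o(n)$ in probability. Thus the value given by Rogers' bound for unrestricted coverings is, in all three terms, the exact threshold for random lattices and the simplex.
\end{abstract}
\maketitle

\section{\bf Introduction}

Write $\zzz$ for the set of vectors $\ba=(a_1,\dots,a_d)$ of integers $a_i\ge2$ with no common factor. The semigroup generated by $a_1,\dots,a_d$ omits only finitely many natural numbers, and the largest of them is the Frobenius number $F(\ba)$. Arnold \cite{Ar} asked for the size of $F(\ba)$ when $\ba$ is large and random. For $d=3$, a limit distribution was found by Bourgain and Sinai \cite{BS} and computed by Ustinov \cite{U}.

In higher dimensions the answer involves lattice coverings, through the work of Kannan \cite{Ka} and of Aliev and Gruber \cite{AG}. Put $n=d-1$. Let $\Omega_0$ be the space of lattices of covolume one in $\R^n$, with its invariant probability measure $\bar\mu_0$, and let $\Delta=\{x\in\R^n: x_i\ge0,\ \sum x_i\le1\}$. The covering radius and the covering density of $L\in\Omega_0$ are
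\[
Q_0(L)=\inf\{t>0: t\Delta+L=\R^n\},\qquad \Theta(L)=\vol\big(Q_0(L)\Delta\big)=Q_0(L)^n/n!.
\]

\begin{Thm}[Marklof \cite{M}]\label{marklof}
Let $d\ge3$, and let $\cD\subset\R^d_{>0}$ be bounded, with non-empty interior and boundary of measure zero. For every $R\geq0$, the proportion of $\ba\in\zzz\cap T\cD$ with
\[
F(\ba)+a_1+\dots+a_d\le R\,(a_1\cdots a_d)^{1/(d-1)}
\]
tends to $\bar\mu_0(Q_0\le R)$ as $T\to\infty$.
\end{Thm}

For fixed $d$ this theorem is well understood. Li \cite{Li} obtained a polynomial rate of convergence and the sharp order of the tail, and Str\"ombergsson \cite{St} found the asymptotics of the tail. None of this says where the distribution lies when $d$ is large. Trivially $\Theta\ge1$. Str\"ombergsson showed that $\Theta\le1.757^n$ with high probability, and asked whether $\Theta^{1/n}\to1$. Ordentlich, Regev and Weiss \cite{ORW1} confirmed this by proving that $\Theta$ is typically $O(n^2)$. More recently Li and Liu \cite{LL} constructed lattice coverings of density $n\log n\,(\log\log n)^{O(1)}$ for every convex body, and this was improved to $O(n\log n)$ in \cite{O}. These constructions use special lattices and give no information on $\bar\mu_0$.

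We determine the typical value of $\Theta$ up to $o(n)$.

\begin{Thm}\label{cover}
For every $\delta>0$,
\[
\lim_{n\to\infty}\bar\mu_0\big\{L: \big|\Theta(L)-(n\log n+n\log\log n+n)\big|\le\delta n\big\}=1 .
\]
\end{Thm}

Together with Theorem \ref{marklof}, this immediately gives the following.

\begin{Thm}\label{frob}
For every $\delta>0$ there is $d_0$ with the following property. If $d\ge d_0$, if $\cD$ is as in Theorem \ref{marklof}, and if $T$ is large enough in terms of $\delta$, $d$ and $\cD$, then a proportion at least $1-\delta$ of the vectors $\ba\in\zzz\cap T\cD$ satisfy
\[
\left|\frac{(F(\ba)+a_1+\dots+a_d)^{d-1}}{(d-1)!\,a_1\cdots a_d}-\big(d\log d+d\log\log d+d\big)\right|\le\delta d .
\]
\end{Thm}

The quotient on the left is the volume approximation to the number of representations of an integer near $F(\ba)$. So the last gap of the semigroup occurs where about $d\log d$ representations are expected. By Stirling's formula, the limit distribution in Theorem \ref{marklof} concentrates within $o(1/\log d)$ of the point
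\[
\frac1e\left(d-1+\frac32\log d+\log\log d+\frac12\log2\pi+\frac{\log\log d+1}{\log d}\right).
\]
The bounds $1\le\Theta\ll n^2$ confine it only to an interval of length about $\frac2e\log d$. By \cite{MS}, Theorem \ref{cover} applies equally to the limit law for diameters of random directed circulant graphs with many generators.

The expression in Theorem \ref{cover} is Rogers' bound \cite{R2} for coverings by arbitrary translates of a convex body, in the refined form of Fejes T\'oth \cite{FT}. Thresholds for independent random translates were studied in \cite{J} and \cite{BGLPS}. Our lower bound concerns typical lattices only, and we make no claim about the best lattice covering by simplices.

Here is the reason for the three terms. If the lattice points formed a Poisson process, a simplex of volume $V$ would be empty with probability $e^{-V}$. The translates of an empty simplex which remain empty would fill a set of volume about $V^{-n}$. So empty simplices of volume $V$ should be abundant until $V=n\log V$, and they can be enlarged by a further volume $n$. The difficulty is that a random lattice is known to look Poisson only in sets of volume at most $cn$ (Rogers \cite{R3}, Schmidt \cite{Sc}, Klartag \cite{K2}). Indeed, more than $n+1$ lattice points are never affinely independent.

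We get around this by applying a small Gaussian shear to the lattice, which does not change its distribution. The shear has of order $n^2$ parameters. Each facet of the simplex meets only a few lattice points, and the shear moves these across the facet almost independently. For the upper bound we let the facets recede at a small price, which prevents any facet from being crowded. For the lower bound we apply the second moment method to empty simplices having a lattice point just behind almost every facet, and then use Gaussian concentration. Brownian deformations were introduced into the lattice packing problem by Klartag \cite{K1}. The use of concentration to amplify a weak second moment estimate goes back to Frieze \cite{Fr}.

\medskip
\textbf{Organization of the paper.} Section 2 sets up coordinates and collects the facts on random lattices that we need. Section 3 proves the upper bound in Theorem \ref{cover}, and Section 4 proves the lower bound. These two sections are independent of each other.

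\medskip
\textbf{Notation.} The dimension $n=d-1$ is large, and all asymptotic notation refers to $n\to\infty$. The letters $c,C$ denote positive absolute constants. We put
\[
\ell=\log\log n,\qquad \eps=n^{-1/10},\qquad m=\lfloor n/4\rfloor,\qquad n'=n-2m .
\]
The Euclidean norm is $|\cdot|$, and $P_U$ is the orthogonal projection onto $U$.

\section{\bf Random Lattices and Shears of the Simplex}

We work in the affine space $\cA=\{y\in\R^d:\sum y_a=d\}$, whose space of translations is $\cA_0=\{z:\sum z_a=0\}$. For $\zeta\in\R^d$ put
\[
S(\zeta)=\{y\in\cA: y_a\ge\zeta_a\text{ for all }a\},\qquad S=S(0).
\]
Given a parameter $V\in[n,2n\log n]$, we normalize volume by $\vol S=V$. Thus $\vol=V\,n!\,d^{-n}\,dy_1\cdots dy_n$, and $S(\zeta)$ is a homothetic copy of $S$ with
\begin{equation}\label{volume}
\vol S(\zeta)=V\Big(1-\frac1d\sum_a\zeta_a\Big)_+^n .
\end{equation}
For $z\in\cA_0$ let $\|z\|=\sum_a z_a^+=\sum_a z_a^-$. Since $S\cap(S+z)=S(z^+)$,
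\begin{equation}\label{overlap}
\vol\big(S\cap(S+z)\big)\le Ve^{-\|z\|/2}.
\end{equation}

From now on $L$ is a random lattice of covolume one in $\cA_0$. A \emph{grid} is a translate $X=L+x\subset\cA$, and a random grid is obtained by taking $x$ uniform modulo $L$. The number $\Theta(L)$ is the supremum of the volumes of the simplices $S(\zeta)$ that are missed by some translate of $L$.

We call the coordinates $1,\dots,2m$ \emph{paired} and the coordinates $2m+1,\dots,n$ \emph{driving}. For $D\in\R^m$ we write $y+D$ for $y+\sum_aD_a(e_{2a-1}-e_{2a})$. Let
\[
f(y)=\frac1{\sqrt{n'}}\,(y_b-1)_{2m<b\le n}\in\R^{n'},
\]
and let $\dot f$ be the linear part of $f$. An $m\times n'$ matrix $B$ with rows $B_a$ defines the shear
\[
g_By=y+Bf(y).
\]
It preserves $f$ and volume, and hence also the distribution of a random grid. We write $g_BL$ for the image of $L$ under its linear part. For $t\ge0$, let $S_t$ be the simplex obtained from $S$ by relaxing the paired constraints to $y_a\ge-t$.

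\head{Known Estimates for Random Lattices}

\begin{Lem}[Siegel, Rogers \cite{R1}]\label{siegel}
Let $j\le n$, and let $G\ge0$ be a Borel function on $\cA^j$. The expected sum of $G$ over the affinely independent $j$-tuples in a random grid $X$ is $\int G$. In particular $\sum_{y\in X}g(y)$ has mean $\int g$ and variance $\int g^2$.

If $X,X'$ are independent random translates of the same $L$, the expected sum of $G$ over the tuples in $X^i\times X'^{\,j-i}$ whose vectors $f(y)$ are linearly independent is at most $\int G$.
\end{Lem}

Both statements follow from Rogers' formula for linearly independent lattice vectors, after integrating over the translations.

\begin{Lem}\label{lowertail}
Let $g:\cA\to[0,1]$ be Borel and compactly supported, with $\mu=\int g\ge n$. For $0<\vartheta<1$,
\[
\PP\Big(\sum_{y\in X}g(y)\le(1-\vartheta)\mu\Big)\le2e^{-\vartheta^2n/20}.
\]
\end{Lem}

\begin{proof}
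Put $\eta_n=\frac n4\log\frac{27}{16}-3\log n$. The theorem of Rogers and Schmidt \cite[Theorem 2.3]{ORW1} states that $\PP(X\cap J=\emptyset)=e^{-\vol J}+O(e^{-\eta_n})$ for Borel sets $J$ with $\vol J\le\eta_n$.

Let $\lambda=\vartheta n/(10\mu)$. Cut $\cA$ into small cubes, give the cubes independent uniform marks in $[0,1]$, and let $J$ be the set where the mark is less than $\lambda g$. As the mesh tends to zero, $\vol J\to\lambda\mu$ in probability, and we obtain $\EE\prod_{y\in X}(1-\lambda g(y))\le2e^{-\lambda\mu}$. On the event in question the product is at least $e^{-\lambda(1+\lambda)(1-\vartheta)\mu}\ge e^{-\lambda\mu(1-\vartheta/2)}$. Now apply Markov's inequality.
\end{proof}

\begin{Lem}[{a case of \cite[Theorem 1.1]{ORW2}}]\label{smooth}
Let $K$ be a bounded convex set with $\vol K\ge n^{20}$. With probability at least $1-1/n$, every translate of $L$ has between $(1-1/n)\vol K$ and $(1+1/n)\vol K$ points in $K$.
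\end{Lem}

\begin{Lem}\label{goodL}
There is an absolute constant $c_0\in(0,1/10]$ such that, with probability $1-o(1)$:
\begin{itemize}
\item[(i)] every non-zero $w\in L$ with $\sum|w_a|\le5d$ has $|\dot f(w)|\ge c_0$;
\item[(ii)] an affine subspace of dimension at most $\sqrt n$ contains at most $\exp(C\log^2n)$ points $y$ with $|y|\le3\sqrt n$ of any translate of $L$.
\end{itemize}
\end{Lem}

\begin{proof}
The set of vectors $w$ violating (i) has volume at most $C^n(Cc_0)^{n'}$, so (i) follows from Siegel's formula.

For (ii) we combine two results, as in \cite{LR}. The Euclidean covolume of $L$ is at least one. By \cite[Proposition 3]{SW}, with probability $1-o(1)$ every sublattice of rank $j$ has determinant at least $(cn^{(1-j/n)/2})^j$. For $j\le\sqrt n$ this is at least $(c\sqrt n/2)^j$. The reverse Minkowski theorem \cite{RS} states that if a lattice of rank $j$ has no sublattice of determinant less than one, then $\sum_w e^{-\pi t^2|w|^2}\le3/2$ for $t=10(\log j+2)$. Apply it, after rescaling, to the lattice generated by the differences of the points in (ii).
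\end{proof}

\head{The Driving Coordinates}

Call $y$ \emph{regular} if its driving coordinates satisfy
\[
0\le y_b\le\log^2n,\qquad \big||f(y)|^2-1\big|\le\eps,\qquad \sum_b(y_b-3)_+^2\ge n/100 .
\]

\begin{Lem}\label{tails}
Let $W_t=n^2e^{2mt}$. Then $\vol S_t\le W_t$, and the following bounds hold for subsets of $S_t$.
\begin{itemize}
\item[(i)] The points with a driving coordinate above $\log^2n$ have volume at most $W_t\,ne^{-\log^2n}$. The other irregular points have volume at most $W_te^{-\sqrt n}$.
\item[(ii)] If $|\theta|\le2$ and $u\ge n^{-0.45}$, the regular points with $|\theta\cdot f|\ge u$ have volume at most $2W_t\exp(-cu^2n/\log^4n)$.
\item[(iii)] If $u\ge2$, the points with $|f|\ge u$ have volume at most $W_te^{-cu\sqrt n}$.
\item[(iv)] The points whose driving coordinates all exceed $n^{-1}\log^2n$ have volume at most $W_te^{-c\log^2n}$.
\end{itemize}
\end{Lem}

\begin{proof}
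Fix the driving coordinates, with sum $s$. The paired coordinates then range over a set of Lebesgue measure $(d-s+2mt)_+^{2m}/(2m)!\le e^{d-s+2mt}$. By Stirling's formula, the marginal of $\vol|_{S_t}$ on the driving coordinates is therefore at most $W_t$ times the law of independent standard exponential variables. For that law, (i) and (ii) follow from Hoeffding's inequality after truncation at $\log^2n$, (iii) is the exponential concentration of the norm \cite{Le}, and (iv) is immediate.
\end{proof}

Put $c_1=c_0/10$.

\begin{Lem}\label{angle}
Let $y,y'$ be regular, and let $U$ be a subspace of $\R^{n'}$. Suppose that $|P_Uf(y)|\le c_1$, $|P_Uf(y')|\le c_1$ and $f(y')\in U+\R f(y)$. Then $|f(y)-f(y')|\le3c_1$.
\end{Lem}

\begin{proof}
The components of $f(y)$ and $f(y')$ orthogonal to $U$ are parallel, and their lengths differ by at most $c_1^2+2\eps$. So one of $|f(y)\pm f(y')|$ is at most $3c_1$. Since $y_b+y_b'-2\ge y_b-2$, regularity gives $|f(y)+f(y')|\ge1/10>3c_1$.
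\end{proof}

\section{\bf Brownian Shears and the Upper Bound}

Let $u(L)$ be the measure of the set of $x$ modulo $L$ for which $L+x$ misses $S$. In this section we extend the upper bound of Rogers and Schmidt for $u(L)$ beyond the range $V\le cn$.

\begin{Thm}\label{void}
If $n\le V\le2n\log n$, then $u(L)\le\exp(-V+n^{0.998})$ with probability $1-o(1)$.
\end{Thm}

Throughout the section we put
\[
\sigma=\frac{\log^5n}{n},\qquad\kappa=n^{1.01},\qquad\eta=n^{-0.005}.
\]
Let $\cW$ be the convex set of those $y\in S_{2\sigma\log n}$ for which $|y|\le3\sqrt n$, $|f(y)|^2\le1+\eps$, and all driving coordinates are at most $\log^2n$. Its volume is at most $\exp(\log^7n)$.

\begin{Lem}\label{decor}
There are a set of lattices of probability $1-o(1)$ and an exceptional set of grids of probability at most $\exp(-n^{1.1})$ with the following property. Let $X$ be a non-exceptional translate of a lattice in the first set. Then $X\cap\cW$ has at most $2\exp(\log^7n)$ points. After deleting at most $\exp(\log^3n)$ of them, we are left with a set $Y$ of regular points such that $|f(y)\cdot f(y')|\le\eps$ for all distinct $y,y'\in Y$.
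\end{Lem}

\begin{proof}
The irregular points of $\cW$ lie in two convex sets, each of volume at most one by Lemma \ref{tails}(i). Enlarge these two sets and $\cW$, where necessary, to convex sets of volume $n^{20}$. Lemma \ref{smooth} then bounds $|X\cap\cW|$ as claimed, and shows that at most $4n^{20}$ points are irregular. We delete those. We also assume that $L$ satisfies Lemma \ref{goodL}.

We now build a list of the remaining points whose vectors $f$ are linearly independent. Let $U$ be the span of the vectors listed so far. A step is of one of two kinds.
\begin{itemize}
\item[(a)] If some point has $f(y)\notin U$ and $|P_Uf(y)|>c_1$, add it to the list.
\item[(b)] Otherwise, if two distinct points have $f(y),f(y')\notin U$ and $|f(y)\cdot f(y')|>\eps$, add both.
\end{itemize}
In case (b) the new vectors are independent modulo $U$, by Lemmas \ref{angle} and \ref{goodL}(i).

Let $j=\lceil n^{0.4}\rceil$. In each of the first $j$ steps, the possible choices form a set of measure at most $\exp(-n^{0.79})$. This follows from Lemma \ref{tails}(ii), where in case (a) we use a net of $5^{2j}$ unit vectors in $U$. By Lemma \ref{siegel}, the probability that $X$ contains a list of $j$ steps is at most $2^j\exp(-jn^{0.79})\le\exp(-n^{1.1})$. Such grids are declared exceptional.

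For any other grid the process stops with $\dim U\le2j$, and we delete the points with $f(y)\in U$. By Lemma \ref{siegel}, almost surely any $n'$ or fewer affinely independent points of $X$ have linearly independent vectors $f$. So the points just deleted lie in an affine subspace of dimension less than $2j$, and Lemma \ref{goodL}(ii) bounds their number.
\end{proof}

We next define a smoothed simplex whose paired facets can recede. Let $\chi(u)=1/(1+e^{-u})$, and let $\zeta_1,\dots,\zeta_{2m}$ be independent with distribution function $\chi(\kappa u)$. For $\xi\in\R_{\geq0}^m$ define $\zeta^\xi\in\R^d$ by
\[
\zeta^\xi_{2a-1}=\eta/n+\xi_a+\zeta_{2a-1},\qquad \zeta^\xi_{2a}=\eta/n+\xi_a+\zeta_{2a}\qquad(1\le a\le m),
\]
the other coordinates being zero. With $G$ an independent standard Gaussian vector in $\R^m$, put
\[
\psi(y;\xi,v)=\PP\big(y+\sqrt v\,G\in S(\zeta^\xi)\big).
\]
Let $\nu$ be the law under which the $\xi_a$ are independent exponential variables of rate $\kappa$.

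\begin{Prop}\label{ito}
Let $Y$ be as in Lemma \ref{decor}, and let $B$ have independent centered Gaussian entries of variance $\sigma^2/(1+\eps)$. Then
\[
\PP_B\big(g_BY\cap S=\emptyset\big)\le\exp(n^{0.93})\int\prod_{y\in Y}\big(1-\psi(y;\xi,\sigma^2)\big)\,d\nu(\xi).
\]
\end{Prop}

\begin{proof}
For the points considered here the unpaired constraints hold, so
\[
\psi=\prod_{a=1}^m\EE\Big[\chi\big(\kappa(y_{2a-1}+\sqrt vG_a-\tfrac\eta n-\xi_a)\big)\,\chi\big(\kappa(y_{2a}-\sqrt vG_a-\tfrac\eta n-\xi_a)\big)\Big].
\]
Let $\partial_a$ be the derivative in the direction $e_{2a-1}-e_{2a}$, and let $p_a=-\partial\psi/\partial\xi_a\ge0$. From $0<\chi'\le\min(\chi,1-\chi)$ and $|\chi''|\le\chi'$ we get
\begin{equation}\label{deriv}
|\partial_a\psi|\le p_a\le2\kappa(1-\psi),\qquad|\partial p_a/\partial\xi_a|\le2\kappa p_a .
\end{equation}

Write $B=B(1)$, where $B(s)$ is a Brownian motion. Put
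\[
v_y(s)=\sigma^2\Big(1-\frac{s|f(y)|^2}{1+\eps}\Big),\qquad\psi_y=\psi\big(g_{B(s)}y;\xi,v_y(s)\big),\qquad Z_s=\int\prod_{y\in Y}(1-\psi_y)\,d\nu(\xi).
\]
Each $\psi_y$ is a martingale in $s$. Let $\langle\cdot\rangle$ be the average over $\xi$ with respect to the probability measure proportional to the integrand of $Z_s$. Set
\[
H=\sum_y\log(1-\psi_y),\qquad H_a=\frac{\partial H}{\partial\xi_a}=\sum_y\frac{p_a}{1-\psi_y}\ge0 .
\]
By \eqref{deriv}, $\partial H_a/\partial\xi_a\ge-4\kappa H_a$. The $\xi_a$-derivatives of $e^{H-\kappa\xi_a}$ and $H_ae^{H-\kappa\xi_a}$ have non-positive integrals over $[0,\infty)$. This gives
\[
\langle H_a\rangle\le\kappa,\qquad\langle H_a^2\rangle\le\kappa\langle H_a\rangle-\langle\partial H_a/\partial\xi_a\rangle\le5\kappa^2 .
\]
These bounds hold for every position of the points. By It\^o's formula, the drift of $Z_s$ is
\[
\frac{\sigma^2Z_s}{2(1+\eps)}\sum_{a=1}^m\Big\langle\sum_{y\ne y'}f(y)\cdot f(y')\,\frac{\partial_a\psi_y}{1-\psi_y}\,\frac{\partial_a\psi_{y'}}{1-\psi_{y'}}\Big\rangle\le\frac{\eps\sigma^2Z_s}2\sum_a\langle H_a^2\rangle\le3\eps m\sigma^2\kappa^2Z_s .
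\]
Hence $\EE Z_1\le\exp(n^{0.92+o(1)})Z_0$.

Suppose that $g_BY$ misses $S$. Then every $g_By$ has a negative paired coordinate. Since $v_y(1)\le2\eps\sigma^2$, it follows that $\psi_y\le\exp(-n^{0.004})$ at time $1$, for all $\xi$. As $|Y|\le2\exp(\log^7n)$, we have $Z_1\ge1/2$. The proposition follows from Markov's inequality.
\end{proof}

\begin{Lem}\label{count}
With probability $1-o(1)$ the lattice $L$ has the following property. For every translate $X$ of $L$, every $Y$ obtained from $X\cap\cW$ by deleting at most $\exp(\log^3n)$ points, and every $\xi$ with $\sum\xi_a\le\eta$,
\[
\sum_{y\in Y}\psi(y;\xi,\sigma^2)\ge(1-7\eta)V .
\]
\end{Lem}

\begin{proof}
The function $\phi(y)=\PP(y+\sigma G\in S(4\eta e_d))$ is log-concave, and $\int\phi\ge(1-4\eta)V$. By \eqref{overlap}, $\int\phi^2\le V\exp(-c\log^5n)$.

Let $\cW_0$ be defined like $\cW$, but with $S_{\sigma\log n}$ in place of $S_{2\sigma\log n}$ and $2\sqrt n$ in place of $3\sqrt n$. A uniform point of $S$ has the form $d(E_a)_a/\sum E_a$, with independent standard exponential $E_a$. Chebyshev's inequality and the exponential and Gaussian tail bounds therefore give $\int_{\cA\setminus\cW_0}\phi\le V/\sqrt n$. Put $t_1=\exp(-\log^4n)$ and
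\[
\tilde\phi=\min(\phi,t_1)\one_{\cW_0}=\int_0^{t_1}\one_{K_t}\,dt,\qquad K_t=\{\phi>t\}\cap\cW_0 .
\]
Then $\int\tilde\phi\ge\int_{\cW_0}\phi-t_1^{-1}\int\phi^2\ge(1-5\eta)V$.

The sets $K_t$ are convex. Those of volume less than $n^{20}$ contribute at most one to $\int\tilde\phi$. We apply Lemma \ref{smooth} to each of the others. The levels at which its conclusion fails contribute at most $V/n$ in expectation, and hence at most $V/\sqrt n$ with probability $1-o(1)$. In that case every translate $X$ of $L$ satisfies
\begin{equation}\label{allx}
\sum_{y\in X}\tilde\phi(y)\ge(1-6\eta)V .
\end{equation}

With probability at least $1-1/n$ we have $\max|\zeta_a|\le1/n$ and $\sum\zeta_a\le\eta$. Then $s=\sum_a\zeta_a^\xi\le4\eta$. The vector $w=\zeta^\xi-se_d\in\cA_0$ does not change the driving coordinates, and
\[
S(4\eta e_d)+w\subset S(\zeta^\xi),\qquad\{\tilde\phi>0\}+w\subset\cW .
\]
So $\psi(y;\xi,\sigma^2)$ is at least the expectation of $\tilde\phi(y-w)$ on this event. We apply \eqref{allx} to $X-w$. The deleted points contribute at most $t_1\exp(\log^3n)<1$.
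\end{proof}

\head{Proof of Theorem \ref{void}:}
Let $\mathcal L$ be the set of lattices satisfying Lemmas \ref{decor} and \ref{count}. We have $\nu(\sum\xi_a>\eta)\le2^me^{-\kappa\eta/2}\le e^{-V}$. So for a non-exceptional translate $X$ of $L\in\mathcal L$, Proposition \ref{ito} and Lemma \ref{count} give
\[
\PP_B(g_BX\cap S=\emptyset)\le\exp(-V+n^{0.996}).
\]
Integrating over $X$, we obtain
\[
\EE\big[\one_{\mathcal L}(L)\,u(g_BL)\big]\le\exp(-V+n^{0.996})+\exp(-n^{1.1}).
\]
Since $g_BL$ has the same distribution as $L$, Markov's inequality completes the proof. \qed

\head{Proof of the upper bound in Theorem \ref{cover}:}
We use Rogers' completion argument \cite{R2}. Take $s=1/(n\log n)$ and $V=n\log(1/s)+n^{0.999}$, and choose an origin in $S$. By Siegel's formula, $sS$ injects into the torus $\cA/L$ with probability $1-o(1)$. If a grid $X$ misses $(1+s)S=S+sS$, then $X-z$ misses $S$ for every $z\in sS$, and so $u(L)\ge s^nV$. By Theorem \ref{void} this has probability $o(1)$. Therefore, with probability $1-o(1)$,
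\[
\Theta(L)\le(1+s)^nV=n\log n+n\log\log n+n+o(n).
\]
\qed

\section{\bf Planted Holes and the Lower Bound}

Fix $\delta\in(0,1)$. In this section
\[
V=n\log n+n\ell+(1-\delta)n,\qquad\sigma=\frac{\ell^2}n,\qquad A=(\log n)^{2/3},
\]
\[
h=\frac1{\ell V},\qquad t_0=\frac1{n(\log n)^{1/10}},\qquad\beta=\frac{2d\ell^3}V .
\]
The matrix $B$ has independent centered Gaussian entries of variance $\sigma^2$. We call $B_a\cdot f(y)$ the $a$-th \emph{displacement} of $y$. We will compare $Bf(y)$ with a vector $D\in\R^m$ of independent centered Gaussians of variance $\sigma^2$, conditioned on $\max|D_a|\le\sigma A$.

\begin{Lem}\label{compare}
Consider a finite family of regular points with $|f(y)\cdot f(y')|\le\eps$ for distinct members. Let $I$ be a set of pairs $(y,a)$ in which each $a$ occurs at most $10n^{0.01}$ times. On the cube $[-\sigma A,\sigma A]^I$, the density of $(B_a\cdot f(y))_{(y,a)\in I}$ is within a factor $\exp(n^{0.93})$ of the density obtained by giving each point its own independent copy of $D$.
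\end{Lem}

\begin{proof}
The rows of $B$ are independent. The $k\le10n^{0.01}$ displacements in one row have covariance $\sigma^2\Gamma$, where $\|\Gamma-\mathrm{Id}\|_{\rm op}\le k\eps$. So on the cube the logarithm of the ratio of the densities for this row is $O(k^2A^2\eps+ke^{-A^2/2})$. Now sum over the $m$ rows.
\end{proof}

\head{Typical Grids}

Let $\cW=S_{\sigma A}$. Its volume is $W=n^{1+o(1)}$. We use the simplices
\[
S^-=S(h,\dots,h),\qquad S^{=}=S(h+\eps\sigma,\dots,h+\eps\sigma),
\]
and the sets
\[
R_a=\{y\in S:y_a<h,\ y_b\ge t_0\text{ for }b\ne a\},\qquad R(z)=\{y\in S^{=}:y+z\notin S^-\},
\]
where $1\le a\le d$ and $z\in\cA_0$. The slabs $R_a$ are disjoint, and they lie just behind the facets of $S^-$. By \eqref{volume},
\[
\vol S^-\ge V-n/\ell,\qquad(1-2nt_0)/\ell\le\vol R_a\le1/\ell .
\]

Put $p(y)=\PP(y+D\in S)$. This function is supported in $\cW$, and by \eqref{overlap}
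\begin{equation}\label{spread}
\int p=V,\qquad\int p^2\le Ve^{-c\ell^2}.
\end{equation}
Note that $e^{c\ell^2}$ grows faster than any power of $\log n$. Call $y$ \emph{heavy} if $p(y)>p_0=(\log n)^{-10}$. For a grid $X$, let $Y$ be the set of points of $X\cap\cW$ that are not heavy. Let $q_a(y)=\PP(y+D\in R_a)$ if this probability is at least $n^{-10}$, and let $q_a(y)=0$ otherwise. For $1\le a,b\le d$ and $t\in\mathcal T=\{2^j\sigma A\le1:j\ge0\}$, put
\[
Q_a=\sum_{y\in Y}q_a(y),\qquad\mu_b(t)=2\ell\sum_{y\in Y,\ y_b\le t}\ \sum_aq_a(y).
\]

A pair $(y,a)$ with $y\in Y$ is \emph{active} if $\min(y_{2a-1},y_{2a})\le2\sigma A$. If the displacements of $y$ are at most $\sigma A$ in absolute value, then the active ones alone decide which of the sets $S$, $S^-$, $R_b$ contain its image.

We say that $B$ is \emph{safe} for $X$ if the following three conditions hold.
\begin{itemize}
\item[(S1)] $\|B\|_{\rm op}\le\sigma n^{0.53}$, and all displacements of points of $X\cap\cW$ lie in $[-\sigma A,\sigma A]$.
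\item[(S2)] No $y\in X\setminus\cW$ has $g_By\in S$.
\item[(S3)] No $y\in X$ with $|f(y)|>2$ has $g_By\in S_t$, where $t=\sigma n^{0.497}|f(y)|$.
\end{itemize}

\begin{Def}
A grid $X$ is \emph{typical} if it has the following properties.
\begin{itemize}
\item[(T1)] $X\cap\cW$ has at most $W+n^{0.6}$ points, of which at most $n(\log n)^{-10}$ are heavy. All of them are regular and have a driving coordinate at most $n^{-1}\log^2n$. Distinct points satisfy $|f(y)\cdot f(y')|\le n^{-0.45}$. Every slab $\{t\le y_a\le t+4\sigma A\}$ contains at most $n^{0.01}$ of them.
\item[(T2)] $\sum_Yp(y)\le V+n/\ell$ and $\sum_Y\PP(y+D\in S^-)\ge V-2n/\ell$. Moreover $Q_a\ge(1-1/\ell)/\ell$ for all but $n/\ell^2$ indices $a$.
\item[(T3)] $\sum_{b}\sum_{t\in\mathcal T}(\mu_b(t)-7nt)_+\le n(\log n)^{-5}$.
\item[(T4)] If $\|z\|>n^{0.1}$, then at most $n^{0.98}$ points of $X\cap\cW$ lie in $\cW+z$.
\item[(T5)] The sum $\sum_Y\PP(y+D\in R(z))$ is at least $n\ell^2/4$ whenever $\|z\|\ge\beta$, and at least $V/4$ whenever $\|z\|\ge3\ell$.
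\item[(T6)] Conditionally on any values of the active displacements in $[-\sigma A,\sigma A]$, the matrix $B$ is safe with probability at least $1/2$.
\end{itemize}
\end{Def}

\begin{Lem}\label{typical}
A random grid is typical with probability $1-o(1)$.
\end{Lem}

\begin{proof}
(T1). Apart from the last assertion, this follows from Lemmas \ref{siegel} and \ref{tails} together with \eqref{spread}. The bound on inner products shows that any $n^{0.4}$ points of $X\cap\cW$ have linearly independent vectors $f$. Every slab in question meets $\cW$ within one of $O(n^3)$ fixed slabs of twice the width, and each of these meets $\cW$ in volume $n^{o(1)}$. With $k=\lceil n^{0.01}\rceil$, the expected number of affinely independent $k$-subsets in one of them is $n^{o(k)}/k!$. This proves the last assertion.

(T2). By \eqref{spread}, the heavy points account for at most $n(\log n)^{-20}$ of $\int p$, and hence of $\sum_a\int q_a$. The threshold in the definition of $q_a$ changes $\int q_a$ by at most $Wn^{-10}$. The first two sums have variance at most $V$, and $Q_a$ has variance at most $p_0/\ell$. Now apply the inequalities of Chebyshev and Markov.

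(T3). If $y_b\le t$ then $(y+D)_b\le2t$. So the mean of $\mu_b(t)$ is at most
\[
2\ell\sum_a\vol(R_a\cap\{y_b\le2t\})\le2(1+2dt)\le6nt,
\]
and its variance is at most $2\ell p_0\cdot6nt$. Hence $\EE(\mu_b(t)-7nt)_+\le12\ell p_0$. Sum over $b$ and $t$, and apply Markov's inequality.

For the next two properties we use a simple remark. Suppose $\|z\|\ge2dq$ and $j\le d$. Then each of $z^+$ and $z^-$ dominates a vector $qk$, where $k$ has non-negative integer entries with sum $j$. There are at most $\binom{d+j}{j}$ such vectors $k$.

(T4). Take $q=n^{0.1}/(2d)$ and $j=\lfloor n^{0.91}\rfloor$. The set $\cW\cap(\cW+z)$ lies in the simplex $\cW_k$ obtained by moving the $a$-th facet of $\cW$ inwards by $qk_a$, for each $a$. This simplex has volume at most one. Apply Lemma \ref{lowertail} to the indicator of $\cW\setminus\cW_k$, with $\vartheta=n^{-0.03}$. The failure probability $2\exp(-n^{0.94}/20)$ allows a union bound over $k$. We subtract the resulting lower bound from the bound on $|X\cap\cW|$ in (T1).

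(T5). Take $j=\lfloor n/\ell\rfloor$, so that there are $e^{o(n)}$ vectors $k$. Take $q=\ell^3/V$ for the first assertion and $q=\ell/n$ for the second. If $qk\le z^-$, then $R(z)$ contains
\[
\{y\in S^{=}:y_a<h+qk_a\text{ for some }a\}.
\]
By \eqref{volume}, this set has volume at least $(1-o(1))n\ell^2$ and $(1-1/e-o(1))V$ in the two cases. Apply Lemma \ref{lowertail} with $\vartheta=1/2$ to the probability that $y+D$ lies in this set, replaced by zero when $y$ is heavy.

(T6). Let $B'$ be an unconditioned copy of $B$, independent of $X$. With probability $1-o(1)$, the pair $(X,B')$ has the following properties.
\begin{itemize}
\item[(a)] No $y\in X$ with $|f(y)|>2$ has $g_{B'}y\in S_t$, where $t=2\sigma n^{0.497}|f(y)|$.
\item[(b)] If $y\in X\setminus\cW$, $|f(y)|\le2$ and $g_{B'}y\in S_{2\sigma n^{0.02}}$, then $|f(y)\cdot f(y')|\le\eps$ for all regular $y'\in X\cap\cW$.
\item[(c)] If $y\in X$ and $|f(y)|\le2$, and if $y\in\cW$ or $g_{B'}y\in S_\sigma$, then $\max_a|B'_a\cdot f(y)|\le\sigma(A-1)$.
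\item[(d)] $\|B'\|_{\rm op}\le3\sigma\sqrt n$.
\end{itemize}
Here (d) is standard. For the others we apply Lemma \ref{siegel} with $B'$ fixed, recalling that $g_{B'}$ preserves volume and $f$. For (a) we use Lemma \ref{tails}(iii) on dyadic ranges of $|f|$, and for (b) we use Lemma \ref{tails}(ii). For (c), the expected number of offending points is at most $n^{2+o(1)}e^{-(A-1)^2/8}=o(1)$.

So for all $X$ outside a set of probability $o(1)$, (T1) holds and (a)--(d) hold with $B'$-probability at least $1/2$. Fix such $X$ and $B'$, and prescribe the active displacements. The conditioned matrix can be realized as $B=B'+M$, where
\[
M_a=\sum_{y:\,(y,a)\text{ active}}\lambda_{y,a}f(y)
\]
and the coefficients are chosen to produce the prescribed values. Each row has at most $2n^{0.01}$ active pairs. The inverse of their Gram matrix has norm at most $2$ on $\ell^\infty$. By (c) it follows that $|\lambda_{y,a}|\le4\sigma A$, and so $|M_a|\le\sigma n^{0.02}$. With (a) and (d), this gives (S3) and the bound on $\|B\|_{\rm op}$.

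If $f(y)$ has inner product at most $\eps$ in absolute value with all the vectors active in row $a$, then $|M_a\cdot f(y)|\le\sigma$. With (c) and (T1), this completes (S1).

Finally suppose that $y\in X\setminus\cW$ and $g_By\in S$. Then $|f(y)|\le2$ by (S3), so $g_{B'}y\in S_{2\sigma n^{0.02}}$. By (b), $|M_a\cdot f(y)|\le\sigma$ for all $a$, and so $g_{B'}y\in S_\sigma$. By (c), the displacements of $y$ under $B$ are at most $\sigma A$. This forces $y\in\cW$, a contradiction. Thus (S2) holds.
\end{proof}

\head{Planting a Hole}

Let $X$ be typical. For each $a$ with $Q_a\ge(1-1/\ell)/\ell$, independently choose a point $y(a)\in Y$, taking $y$ with probability $q_a(y)/Q_a$. Discard the indices whose point has been chosen more than once. The remaining family $\pi=(y(a))_{a\in I}$ is called a \emph{pattern}, and $y(a)$ is the \emph{blocker} of the facet $a$. Let $N_b(t)$ be the number of blockers with $y_b\le t$. The pattern is \emph{admissible} if
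\begin{equation}\label{admissible}
|I|\ge d-\frac{2n}{\ell^2},\qquad\sum_b\sum_{t\in\mathcal T}\big(N_b(t)-15nt\big)_+\le\frac n{\ell^2}.
\end{equation}

This has probability $1-o(1)$. Indeed, the expected number of discarded indices is at most $\sum_Y(2\ell p(y))^2=o(n/\ell^2)$. Also $N_b(t)$ is bounded by a sum of independent Bernoulli variables of total mean at most $\mu_b(t)$. So $\EE e^{N_b(t)}\le e^{2\mu_b(t)}$, and
\[
\EE\big(N_b(t)-15nt\big)_+\le2\big(\mu_b(t)-7nt\big)_++e^{-nt}.
\]
By (T3), the sum of these bounds is $o(n/\ell^2)$. From now on $\pi$ is conditioned to be admissible.

Let $E(X,\pi)$ be the set of matrices $B$ that are safe for $X$, that map $y(a)$ into $R_a$ for each $a\in I$, and that map all other points of $Y$ outside $S$. By Lemma \ref{compare} and (T6),
\begin{equation}\label{first}
\PP_B\big(E(X,\pi)\big)\ge e^{-n^{0.94}}\,\Pi(X,\pi),\qquad\Pi(X,\pi)=\prod_{a\in I}q_a(y(a))\prod_{\text{other }y\in Y}(1-p(y)).
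\end{equation}
Every factor of $\Pi(X,\pi)$ is at least $n^{-10}$. We define
\[
\Lambda_X(B)=\EE_\pi\frac{\one_{E(X,\pi)}(B)}{\PP_B(E(X,\pi))},\qquad\text{so that}\quad\EE_B\Lambda_X=1 .
\]
A given $B$ belongs to $E(X,\pi)$ for at most one pattern, and this pattern has probability at most $2\prod_{a\in I}q_a(y(a))/Q_a$. Hence, by \eqref{first} and (T2),
\begin{equation}\label{lambda}
\Lambda_X(B)\le\Lambda^*=\exp\big(V+n\log\ell+o(n)\big).
\end{equation}
If $\Lambda_X(B)>0$, then every point of $X$ that is mapped into $S$ is either heavy or a blocker. In particular, only heavy points are mapped into $S^-$.

\head{The Second Moment}

We use primes for the objects attached to a second translate $X'$ of $L$.

\begin{Lem}\label{cross}
There is an exceptional set of pairs $(X,X')$, of probability at most $\exp(-n^{1.01})$, with the following property. Suppose that $L$ satisfies Lemma \ref{goodL}(i), that $X$ and $X'$ are typical, and that the pair is not exceptional. After deleting at most $n^{0.82}$ points from $Y$ and $Y'$, all remaining pairs $(y,y')\in Y\times Y'$ with $|f(y)\cdot f(y')|>\eps$ have the same difference $z_0=y-y'$, and $|\dot f(z_0)|\le3c_1$.
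\end{Lem}

\begin{proof}
Consider lists of pairs $(y_i,y_i')\in X\times X'$ of regular points of $\cW$ such that $|f(y_i)\cdot f(y_i')|>\eps$ and all the vectors $f(y_i),f(y'_i)$ are linearly independent. By Lemmas \ref{siegel} and \ref{tails}(ii), the probability that there is a list of length $\lceil n^{1/4}\rceil$ is at most $\exp(-n^{1.01})$. These are the exceptional pairs.

Otherwise take a maximal list, and let $U$ be its span. By (T1), the Gram matrix of $f(Y)$ has norm at most $n^{0.56}$. So $\sum_Y|P_Uf(y)|^2\le n^{0.56}\dim U$, and the same holds for $Y'$. We delete the points with $|P_Uf|>c_1$.

For a remaining pair with $|f(y)\cdot f(y')|>\eps$, maximality gives $f(y')\in U+\R f(y)$. So $|\dot f(y-y')|\le3c_1$ by Lemma \ref{angle}. Two such differences are congruent modulo $L$, and hence are equal by Lemma \ref{goodL}(i).
\end{proof}

With probability $1-o(1)$ the lattice $L$ has three properties: it satisfies Lemma \ref{goodL}(i), its typical translates have measure at least $1/2$, and its exceptional pairs of translates have measure at most $\exp(-n^{1.01}/2)$. Fix such an $L$. Put $\Lambda_X=0$ if $X$ is not typical, and let
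\[
Z(B)=\int_{\cA/L}\Lambda_{L+x}(B)\,dx .
\]
Then $\EE_BZ\ge1/2$.

\begin{Prop}\label{second}
$\EE_BZ^2\le\exp(n^{0.99})+4$.
\end{Prop}

\begin{proof}
We must integrate $\EE_B[\Lambda_X\Lambda_{X'}]$ over pairs of typical grids. By \eqref{lambda}, the exceptional pairs contribute at most one. We divide the others into three classes.

\smallskip
\textbf{Step (i)} Pairs that are not of the form $X'=X-z$ with $\|z\|\le n^{0.1}$.

Apply Lemma \ref{cross}. If a difference $z_0$ occurs, then $X'=X-z_0$, and so $\|z_0\|>n^{0.1}$. By (T4), we can remove all pairs with this difference by deleting at most $n^{0.98}$ further points. Lemma \ref{compare} then applies to the active displacements of all the remaining points of $Y$ and $Y'$ together. Each deleted point removes one factor from $\Pi(X,\pi)\Pi(X',\pi')$. Hence for all admissible patterns
\[
\PP_B\big(E(X,\pi)\cap E(X',\pi')\big)\le e^{n^{0.93}}\,n^{20n^{0.98}}\,\Pi(X,\pi)\,\Pi(X',\pi').
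\]
By \eqref{first}, $\EE_B[\Lambda_X\Lambda_{X'}]\le\exp(n^{0.99})$.

\smallskip
In the remaining cases $X'=X-z$ with $\|z\|\le n^{0.1}$. Then $g_BX'=g_BX-\tilde z$, where $\tilde z=z+B\dot f(z)$. If $B$ is safe, then
\begin{equation}\label{shift}
|B\dot f(z)|\le3\sigma n^{0.13}.
\end{equation}

\textbf{Step (ii)} Pairs with $\beta<\|z\|\le n^{0.1}$.

By Lemma \ref{goodL}(i), the difference $z_0$ in Lemma \ref{cross} can only be $z$. Say that $y\in Y$ and $y'\in Y'$ are \emph{twins} if $y'=y-z$. Make the deletions of Lemma \ref{cross}, and delete the twins of the deleted points as well. Identify each remaining $y'$ that has a twin $y$ with this twin, and assign it the displacement vector $D_{y'}=Bf(y)$. Every other remaining point $y$ of $Y$ or $Y'$ keeps its own displacement $D_y=Bf(y)$. The resulting family satisfies the hypothesis of Lemma \ref{compare}.

Suppose that $\Lambda_X(B)\Lambda_{X'}(B)>0$. By \eqref{shift}, the set $J$ of rows with $|B_a\cdot\dot f(z)|>\eps\sigma$ has at most $\sqrt n$ elements. Ignore the points of $Y'$ that are active in a row of $J$; there are at most $2n^{0.51}$ of them. For all the others,
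\begin{equation}\label{avoid}
y+D_y\notin S^-\quad(y\in Y),\qquad y'+D_{y'}\notin R(z)\quad(y'\in Y').
\end{equation}
To see the second assertion, note that $y'+D_{y'}\in S^{=}$ would imply $g_By'\in S^-$. In the rows outside $J$ the two positions differ by at most $\eps\sigma$, and in the rows of $J$ the point $y'$ is inactive.

The conditions \eqref{avoid} involve only those displacements for which the corresponding coordinate is within $\sigma A$ of one of the thresholds defining $S^-$ or $R(z)$. By (T1) there are at most $10n^{0.01}$ of these in each row. For twins, the two events forbidden in \eqref{avoid} are disjoint, by the definition of $R(z)$. We apply Lemma \ref{compare} and (T2), and sum over the $e^{o(n)}$ possible sets $J$. This gives
\[
\PP_B(\Lambda_X\Lambda_{X'}>0)\le\exp\Big(-V-\sum_{y'\in Y'}\PP\big(y'+D\in R(z)\big)+o(n)\Big).
\]
The set $\{z:\|z\|\le s\}$ has volume at most $V(4s/d)^n$. By \eqref{lambda} and (T5), the ranges $\beta<\|z\|\le3\ell$ and $3\ell<\|z\|\le n^{0.1}$ therefore contribute at most
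\[
V\Big(\frac{12\ell}d\Big)^ne^{V-n\ell^2/4+O(n\log\ell)}\qquad\text{and}\qquad V(4n^{-0.9})^ne^{3V/4+O(n\log\ell)}.
\]
Both are less than one, because $V=n\log n+O(n\ell)$.

\smallskip
\textbf{Step (iii)} Pairs with $\|z\|\le\beta$.

This step determines the third term of the asymptotic formula. Fix $X$ and $B$ with $\Lambda_X(B)>0$. For $a\in I$ let $w^a=g_By(a)\in R_a$. Suppose that also $\Lambda_{X'}(B)>0$. Then $\|\tilde z\|\le2\beta$ by \eqref{shift}. We claim that
\begin{equation}\label{pinned}
a\in I\quad\text{and}\quad w^a_a-h<\tilde z_a\le w^a_a
\end{equation}
for all but $o(n/\ell)$ indices $a$.

Call the blocker of $a$ \emph{exposed} if $w^a_b-\tilde z_b<h$ for some $b\ne a$. For such $b$ we have $\tilde z_b>t_0/2$, which holds for at most $4\beta/t_0$ indices $b$. Moreover $y(a)_b\le\tilde z_b+2\sigma A$. By \eqref{admissible}, the number of exposed blockers is at most
\[
\frac n{\ell^2}+30n\Big(2\beta+2\sigma A\cdot\frac{4\beta}{t_0}\Big)=o(n/\ell).
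\]
The same bound holds for the blockers of $X'$, with $-\tilde z$ in place of $\tilde z$. By (T1), only $o(n/\ell)$ blockers of either grid correspond to heavy points of the other grid.

Now let $a$ be an index that has a blocker in both grids, and suppose that neither blocker is exposed or corresponds to a heavy point. The point $w^a-\tilde z$ of $g_BX'$ is not in $S^-$, and all its coordinates except the $a$-th are at least $h$. So $w^a_a-\tilde z_a<h$.

Next let $w'\in R_a$ be the image of the blocker of $a$ in $X'$. All the coordinates of $w'+\tilde z\in g_BX$ except the $a$-th are at least $h$. Either this point is outside $S$, and then its $a$-th coordinate is negative, or it is the image of a blocker of $X$, and then it equals $w^a$. In both cases $\tilde z_a\le w^a_a-w'_a\le w^a_a$. This proves the claim.

Let $j=\lfloor n/\ell\rfloor$. There are $e^{o(n)}$ ways to choose a set of $j$ indices containing all exceptions to \eqref{pinned}. Given this set, we use the $d-j$ other coordinates of $\tilde z$ and $j-1$ of the exceptional ones as parameters. The former range over intervals of length $h$, and the latter over an $\ell^1$-ball of radius $4\beta$. Since $\beta/(jh)=O(\ell^5)$, the possible $\tilde z$ have volume at most
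\[
e^{o(n)}\cdot\frac{V\,n!}{d^n}\cdot h^{d-j}\,\frac{(8\beta)^{j-1}}{(j-1)!}\le h^ne^{-n+o(n)}.
\]
The map $z\mapsto\tilde z$ preserves volume. By \eqref{lambda} and $\EE_B\Lambda_X=1$, this class therefore contributes at most
\[
\Lambda^*h^ne^{-n+o(n)}=\exp\big(V-n\log V-n+o(n)\big)\le\exp\big(-\delta n+o(n)\big)<1 .\qedhere
\]
\end{proof}

\head{Proof of the lower bound in Theorem \ref{cover}:}
Keep $L$ fixed as above. By Proposition \ref{second} and the Cauchy--Schwarz inequality, the set $\mathcal B=\{B:Z(B)>0\}$ has probability at least $\exp(-n^{0.991})$. The Gaussian concentration inequality \cite{Le} states that
\[
\PP(\mathcal B)\cdot\PP\big(\operatorname{dist}(B,\mathcal B)\ge\sigma t\big)\le e^{-t^2/4},
\]
where the distance is taken in the Hilbert--Schmidt norm. So with probability $1-o(1)$ we can write $B=B^*+M$, where $B^*\in\mathcal B$ and $\sum_a|M_a|^2\le\sigma^2n^{0.994}$. Choose a typical translate $X$ of $L$ with $\Lambda_X(B^*)>0$.

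We now cut down $S^-$ slightly. Start from $\zeta=(h,\dots,h)$, and add $2|M_a|$ to $\zeta_{2a-1}$ and $\zeta_{2a}$ for each $a\le m$. For each heavy point of $X$, choose a driving coordinate that is at most $n^{-1}\log^2n$, and add $2n^{-1}\log^2n$ to the corresponding entry of $\zeta$.

We claim that $g_BX$ misses $S(\zeta)$. Suppose that $y\in X$ and $g_By\in S(\zeta)$. If $|f(y)|>2$, then $g_{B^*}y\in S_t$ with $t=\sigma n^{0.497}|f(y)|$, contrary to (S3). If $|f(y)|\le2$, then $g_{B^*}y\in S^-$, and so $y$ is heavy. But shears do not change the driving coordinates, and one of the driving coordinates of $y$ violates the constraints of $S(\zeta)$. This proves the claim.

By (T1) and the Cauchy--Schwarz inequality,
\[
\sum_a\zeta_a\le dh+4\sqrt m\,\sigma n^{0.497}+2(\log n)^{-8}=o(1/\log n).
\]
By \eqref{volume}, $\Theta(g_BL)\ge\vol S(\zeta)\ge V-o(n)$. This holds with probability $1-o(1)$ over $L$ and $B$, and $g_BL$ has the same distribution as $L$. Since $\delta>0$ was arbitrary, the proof of Theorem \ref{cover} is complete. \qed

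\end{document}
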